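\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[sort]{cite}
\usepackage{fullpage}

\newcommand{\prob}[1]{\mathbb P\left[ #1 \right]}
\DeclareMathOperator{\match}{\mathsf{match}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A Note on Beating Factor Two in Logarithmic Space for Matchings in Low Arboricity Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We show that, for every fixed $\alpha$, one pass and logarithmic space are enough to estimate the maximum matching size of a graph of arboricity $\alpha$ to within a factor smaller than two. The edges may be inserted in any order. The arboricity of a graph is the least number of forests that cover its edges. Equivalently \cite{NW64}, it is at most $\alpha$ when every set of $r\geq 1$ vertices spans at most $\alpha(r-1)$ edges. For planar graphs one can take $\alpha=3$. The estimation problem for these graphs was introduced by Esfandiari et al.~\cite{EHLMO15} and has since been studied in several stream models \cite{BS15,CJMM17,MV18,Jow21,McG26}. See \cite{McG26} for a recent account.

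Cormode et al.~\cite{CJMM17} obtained the first $O(\alpha)$ approximation in polylogarithmic space, by counting the edges that have few later neighbors in the stream. McGregor and Vorotnikova \cite{MV18} refined this to an $(\alpha+2)(1+\epsilon)$ approximation in $O(\epsilon^{-2}\log n)$ space\footnote{Unless bits are mentioned, space is counted in words of $O(\log n)$ bits. Graphs are simple, the algorithm knows $\alpha$ and the number of vertices $n$, and the stream does not depend on the algorithm's coins. A $\rho$ approximation of $\mu$ is a number in $[\mu,\rho\mu]$.}, and theirs remains the best known result. Smaller factors were known only in special cases. These include $2+\epsilon$ for trees \cite{BS15}, and $(\alpha+1)(1+\epsilon)$ for $\alpha\geq 2$ given $\tilde O(\sqrt n)$ space and a stream of adjacency lists (see \cite{Jow21,McG26}). In the other direction, a factor below $3/2$ requires $\Omega(\sqrt n)$ bits \cite{EHLMO15}.

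We obtain the approximation factor
\[
2-\frac{1}{48\alpha^2}+\epsilon\alpha
\]
in $2^{O(\epsilon^{-2}\log(1/\epsilon))}\log n$ space, a bound that does not depend on $\alpha$. The dependence on $\epsilon$ is steep, but $\epsilon=1/2$ already beats $\alpha+2$ for all $\alpha$ in $O(\log n)$ space. For fixed $\alpha$, a smaller $\epsilon$ gives the factor $2-1/(50\alpha^2)$ in $O(\log n)$ space. In particular, the factor for planar graphs drops from $5+\epsilon$ to less than $2$. We also prove that any factor below $2-\sin^2(\pi/(2\alpha+2))$ requires $\Omega(\sqrt n)$ bits. The best factor achievable in logarithmic space is therefore $2-\Theta(1/\alpha^2)$.

\section{Results}

Write $\match(G)$ for the size of a maximum matching of the input graph $G$. Fix an integer $\Delta>2\alpha$, and let $E_\Delta$ consist of the edges $uv$ that are among the last $\Delta$ edges of the stream at $u$ and also among the last $\Delta$ at $v$. The algorithms of \cite{CJMM17,MV18} estimate the size of such a set. We instead weight its edges by running an online fractional matching algorithm on the \emph{reversed} stream. The weight of an edge then depends only on edges that arrive after it, and these can be watched once the edge has been sampled.

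\subsection{An Approximation Factor Below Two}
Let $\kappa=1/(8\alpha)$ and $f(a)=a-\kappa a(1-a)$. This function is increasing on $[0,\infty)$, with $f(0)=0$ and $f(1)=1$. For $a,b\in[0,1]$ define
\[
g(a,b)=\min\{x\geq 0 : f(a+x)+f(b+x)\geq 1\}\ .
\]
Then $g(a,b)\leq 1-\max(a,b)$. If $g(a,b)>0$ then the defining inequality is tight, and since $f(t)\geq t-\kappa/4$ for all $t$,
\begin{equation}\label{eq:tight}
a+b+2g(a,b)\leq 1+\kappa/2\ .
\end{equation}

Process $E_\Delta$ from its last edge to its first. The \emph{load} of a vertex is the total weight given so far to its edges. When $e$ is processed and its endpoints have loads $a$ and $b$, give it the weight $x_e=g(a,b)$. Edges outside $E_\Delta$ have weight $0$. Set
\[
X=\sum_e x_e \qquad\mbox{and}\qquad \lambda=\left(2-\frac1{48\alpha^2}\right)\frac{\Delta+2\alpha}{\Delta-2\alpha}\ .
\]

Water-filling rules of this type, analyzed through a fractional vertex cover, are standard in online matching; see, e.g., \cite{WW15}. Under edge arrivals it is known that the factor two can be beaten on forests and on graphs of bounded degree \cite{BST19}, and that on general graphs it can be beaten by exactly $\Theta(1/n)$ \cite{GKMSW19,Waj26}. We need a margin that depends only on $\alpha$. The graph formed by $E_\Delta$ is an instance of Solomon's matching sparsifier \cite{Sol18}, and the last step of the next proof is a version of his guarantee.

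\begin{theorem}\label{thm:bound}
$X\leq \match(G)\leq \lambda X$.
\end{theorem}

\begin{proof}
For $F\subseteq E_\Delta$, let $x(F)$ be the weight of $F$, let $\ell^F_u\in[0,1]$ be the weight of the edges of $F$ at $u$, and put $Q(F)=\sum_u \ell^F_u(1-\ell^F_u)$. Build $F$ one edge at a time, in processing order. Suppose that adding $e$ raises the $F$-weights at its endpoints to $a$ and $b$. Then $Q$ changes by exactly $2x_e^2+2x_e(1-a-b)$. If $x_e>0$, then $a+b\leq 1+\kappa/2$ by \eqref{eq:tight}, because $F$-weights are at most loads. Hence
\begin{equation}\label{eq:Q}
Q(F)\geq 2\sum_{e\in F}x_e^2-\kappa\, x(F)\ .
\end{equation}

We start with the left inequality. No load exceeds $1$. By Edmonds' description of the matching polytope \cite{Edm65}, it is enough to show that $x(F)\leq (r-1)/2$ whenever $F$ is the set of edges of $E_\Delta$ inside a set $U$ of odd size $r\geq3$. Suppose this fails, and let $\beta=x(F)/|F|$. Since $|F|\leq \alpha(r-1)$ and $|F|\leq r(r-1)/2$, we have $\beta>1/(2\alpha)=4\kappa$ and $\beta>1/r$. By \eqref{eq:Q} and Cauchy--Schwarz,
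\[
Q(F)\geq (2\beta-\kappa)\,x(F)>\frac74\cdot\frac1r\cdot\frac{r-1}2\geq\frac7{12}\ .
\]
On the other hand, the numbers $d_u=1-\ell^F_u$, for $u\in U$, sum to $r-2x(F)<1$. Let $vw$ be the last edge of $F$ to receive positive weight. Then $d_v+d_w\geq 1-\kappa/2$ by \eqref{eq:tight}, and so
\[
Q(F)=\sum_{u\in U}d_u-\sum_{u\in U}d_u^2<1-\frac{(1-\kappa/2)^2}{2}\leq\frac{1+\kappa}2\leq\frac9{16}\ .
\]
This is a contradiction because $9/16<7/12$.

For the right inequality, write $\ell_u$ for the final load of $u$ and $Q=Q(E_\Delta)$. We claim that $Q\geq X/(6\alpha)$. Suppose not, so that $Q<X/6$, and let $H=\{u:\ell_u\geq1/2\}$. For $u\notin H$ we have $\ell_u\leq2\ell_u(1-\ell_u)$, so the edges inside $H$ weigh at least $X-2Q>2X/3$. For $u\in H$ we have $1\leq \ell_u+2\ell_u(1-\ell_u)$, so $|H|\leq 2X+2Q<7X/3$. At most $\alpha|H|$ edges lie inside $H$. Therefore \eqref{eq:Q} and Cauchy--Schwarz give
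\[
Q\geq 2\cdot\frac{(2X/3)^2}{7\alpha X/3}-\frac X{8\alpha}=\frac{43X}{168\alpha}>\frac X{6\alpha}\ ,
\]
a contradiction. This proves the claim. By the definition of $g$, the values $f(\ell_u)$ form a fractional vertex cover of $E_\Delta$. Their sum is $2X-\kappa Q\leq(2-1/(48\alpha^2))X$.

To pass from $E_\Delta$ to $G$, let $y$ be a minimum fractional vertex cover of $E_\Delta$ and let $c$ be its value. We may assume that $y$ takes values in $\{0,1/2,1\}$ \cite{NT74}, so its support $V^+$ has at most $2c$ vertices. Let $B$ be the set of vertices $u$ that have $y_u<1$ and degree greater than $\Delta$ in $G$. Consider one of the last $\Delta$ edges $uv$ at some $u\in B$. If $uv\in E_\Delta$ then $v\in V^+$. Otherwise $v$ has degree greater than $\Delta$, and so $v\in B\cup V^+$. All these edges thus lie inside $B\cup V^+$, which gives $\Delta|B|\leq 2\alpha(|B|+2c)$. Every edge outside $E_\Delta$ has an endpoint of degree greater than $\Delta$, so raising $y$ to $1$ on $B$ produces a fractional vertex cover of $G$. Hence
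\[
\match(G)\leq c+|B|\leq\left(1+\frac{4\alpha}{\Delta-2\alpha}\right)c\leq\lambda X\ . \qedhere
\]
\end{proof}

\subsection{A Local Estimator}
The weight $x_e$ may depend on arbitrarily long sequences of later edges. To remove this dependence we let the loads leak slowly. This is the classical device of shrinking a nonexpansive map to make it a contraction \cite{Hal67}. All norms below are $\ell_1$ norms.

We first record a property of $g$. If $a'=a+h$ with $h\geq0$, then $g(a',b)\leq g(a,b)\leq g(a',b)+h$, since $f$ is increasing. Put $d=g(a,b)-g(a',b)\in[0,h]$. Replacing $a$ by $a'$ changes the pair $(a+g(a,b),\,b+g(a,b))$ by $(h-d,-d)$, a vector of norm $h$. The same holds for the second argument. Therefore
\begin{equation}\label{eq:lip}
g\quad\mbox{and}\quad (a,b)\mapsto\bigl(a+g(a,b),\,b+g(a,b)\bigr)\quad\mbox{are both $1$-Lipschitz.}
\end{equation}

Call $(e,u)$ a \emph{slot} if $e$ is among the last $\Delta$ edges of $G$ at $u$. Let $z$ assign a value $z_{e,u}\in[0,1]$ to each slot. We think of $z_{e,u}$ as a guess for the load of $u$ just before $e$ is processed. Define $x_e(z)=g(z_{e,u},z_{e,v})$ for $e=uv\in E_\Delta$ and $x_e(z)=0$ for all other edges, and let $X(z)=\sum_e x_e(z)$. Put $z^+_{e,u}=z_{e,u}+x_e(z)\in[0,1]$ and define
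\begin{align*}
(\Phi z)_{e,u}&=z^+_{e',u}\ \mbox{ where $e'$ is the next edge of $G$ at $u$ after $e$ (or $0$ if there is none)}\ ,\\
(\Psi z)_{u}&=z^+_{e,u}\ \mbox{ where $(e,u)$ is the earliest slot at the non-isolated vertex $u$}\ .
\end{align*}
Each coordinate of $z^+$ is used exactly once in the pair $(\Phi z,\Psi z)$. Together with \eqref{eq:lip}, this gives
\begin{align}
\|\Phi z\|+\|\Psi z\|&=\|z\|+2X(z)\ ,\label{eq:mass}\\
\|\Phi z-\Phi z'\|+\|\Psi z-\Psi z'\|&\leq\|z-z'\|\ .\label{eq:nonexp}
\end{align}

Fix $\eta\in(0,1/4]$ and let $R=\lceil\eta^{-1}\ln(2/\eta^2)\rceil$. Starting from $z^0=0$, set $z^{r+1}=(1-\eta)\Phi z^r$. The local weights are $w_e=x_e(z^R)\in[0,1]$, and $W=\sum_{e\in E_\Delta}w_e$ is their sum.

\begin{theorem}\label{thm:local}
$(1-\eta)X\leq W\leq(1+\eta)(1+4\eta\Delta)X$.
\end{theorem}

\begin{proof}
Let $z^*_{e,u}$ be the sum of $x_{e'}$ over the edges $e'$ at $u$ that arrive after $e$. Then $x_e(z^*)=x_e$ for all $e$, $\Phi z^*=z^*$, and $\|\Psi z^*\|=2X$. A vertex has at most $\Delta$ slots, so $\|z^*\|\leq2\Delta X$.

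By \eqref{eq:nonexp}, the map $(1-\eta)\Phi$ is a contraction of the unit cube. Let $\bar z$ be its fixed point. From $\|\bar z-z^*\|\leq(1-\eta)\|\bar z-z^*\|+\eta\|z^*\|$ we get $\|\bar z-z^*\|\leq\|z^*\|$, and then $\|\Phi\bar z\|\leq2\|z^*\|$ by \eqref{eq:nonexp}. Hence
\[
D:=\|\Phi\bar z-\bar z\|=\|\Phi\bar z\|-\|\bar z\|=\eta\|\Phi\bar z\|\leq4\eta\Delta X\ .
\]
Equation \eqref{eq:mass} says that $2X(\bar z)=D+\|\Psi\bar z\|$. By \eqref{eq:nonexp} and the triangle inequality,
\[
\bigl|\,\|\Psi\bar z\|-2X\bigr|\leq\|\Psi\bar z-\Psi z^*\|\leq\|\bar z-z^*\|-\|\Phi\bar z-z^*\|\leq D\ .
\]
It follows that $X\leq X(\bar z)\leq X+D\leq(1+4\eta\Delta)X$. Finally, $\|\bar z\|\leq D/\eta\leq2X(\bar z)/\eta$, so \eqref{eq:lip} and the choice of $R$ give
\[
|W-X(\bar z)|\leq\|z^R-\bar z\|\leq(1-\eta)^R\|\bar z\|\leq\eta X(\bar z)\ . \qedhere
\]
\end{proof}

Define the \emph{tree} of an edge $e$ as follows. Its root is $e$. A node $uv$ of depth less than $R$ has as children the next edge at $u$ and the next edge at $v$, when these exist. An edge may occur at several nodes, and there are fewer than $2^{R+1}$ nodes. By induction on $r$, the values of $z^r$ at the slots of $e$ are determined by the nodes of depth at most $r$, provided we know which of them belong to $E_\Delta$. Thus $w_e$ can be computed from the tree of $e$ with this information.

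\subsection{A Logarithmic Space Algorithm}
Figure \ref{fig:alg} gives the algorithm. It samples from $E_\Delta$ by the method of \cite{CJMM17,MV18}: a sampled edge is dropped once it has too many later neighbors, and the sampling rate is halved when the sample overflows. The difference is that each sampled edge also grows its tree. Every node arrives after its parent, so no node is missed. At the end of the stream, a node is in $E_\Delta$ exactly when both of its counters are below $\Delta$.

Local algorithms have been simulated in streams before, using random order, several passes, or polynomial space \cite{MMPS17,SSSV25}. None of these is needed here because the trees only look forward in time.

\begin{figure}[t]
\begin{center}
\fbox{
\begin{minipage}{6.1in}
\noindent{\bf Algorithm 1: {\sc Reverse Water-Filling}}
\begin{enumerate}
\item Let $S$ be an empty collection of trees, $j\leftarrow0$, and $\tau=\lceil C\eta^{-2}\ln n\rceil$ for a large constant $C$.
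\item When an edge $e$ arrives:
\begin{enumerate}
\item For each previously stored node that shares an endpoint $u$ with $e$:
\begin{itemize}
\item Add one to the node's counter for $u$.
\item If this counter is now $1$ and the node has depth less than $R$, attach $e$ as a child, with both counters $0$.
\end{itemize}
\item Discard every tree whose root has a counter equal to $\Delta$.
\item With probability $2^{-j}$, start a new tree with root $e$ and both counters $0$.
\item While $|S|>\tau$: set $j\leftarrow j+1$ and discard each tree independently with probability $1/2$.
\end{enumerate}
\item Let $Y$ be the sum of $w_e$ over the roots $e$ of the trees in $S$.
\item Set $Z=Y$ if $j=0$, and $Z=2^j(Y+\eta\tau)$ otherwise. Return $\lambda Z/(1-\eta)$.
\end{enumerate}
\end{minipage}
}
\end{center}
\caption{The algorithm with parameters $\Delta$ and $\eta$.}\label{fig:alg}
\end{figure}

\begin{theorem}\label{thm:sample}
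With high probability, $W\leq Z\leq W+16\eta\Delta\match(G)$.
\end{theorem}

\begin{proof}
Let $E^t_\Delta$ be defined like $E_\Delta$ for the first $t$ edges of the stream, and let $M=\max_t|E^t_\Delta|$. Each $E^t_\Delta$ has maximum degree at most $\Delta$ and is covered by the endpoints of a maximum matching of $G$. Hence $M\leq2\Delta\match(G)$.

We may generate the coins by giving each edge an independent level $L(e)$ with $\prob{L(e)\geq i}=2^{-i}$. After $t$ edges, the set of roots is then $S^t_j$, where $S^t_i=\{e\in E^t_\Delta:L(e)\geq i\}$ and $j$ has its current value. Write $S_i$ for $S^t_i$ at the end of the stream, and put $Y_i=\sum_{e\in S_i}w_e$. Let $k\geq0$ be the least integer with $M\leq2^{k-1}\tau$. Consider the following events, for all $t$ and all $0\leq i\leq k$:
\begin{enumerate}
\item[(a)] $|S^t_k|\leq\tau$;
\item[(b)] $|S_i|>\tau$, if $2^{-i}|E_\Delta|>2\tau$;
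\item[(c)] $|Y_i-2^{-i}W|\leq\eta\tau$, if $2^{-i}|E_\Delta|\leq2\tau$.
\end{enumerate}
The weights $w_e$ do not depend on the coins, so each event concerns a sum of independent variables in $[0,1]$. By Chernoff bounds, each fails with probability at most $2\exp(-\eta^2\tau/6)$. There are $O(n^2)$ events, so with high probability they all hold.

By (a), the final value of $j$ is at most $k$. Since $|S_j|\leq\tau$, (b) shows that (c) applies to $i=j$. If $j=0$ then $Z=W$. If $j\geq1$ then (c) gives $W\leq Z\leq W+2\eta\tau2^j$, and $\tau2^j\leq\tau2^k<4M$ by the minimality of $k$.
\end{proof}

The algorithm holds at most $\tau+1$ trees, so it uses $O(2^R\tau)=2^{O(\eta^{-1}\log(1/\eta))}\log n$ space\footnote{Real arithmetic is needed only after the pass. We can evaluate $g$ by bisection, and by \eqref{eq:lip} errors at most double at each level of a tree. Thus $O(R+\log n)$ bits of precision give an upper estimate of each $w_e$ that is within $\eta/n^2$. This increases $Z$ by $O(\eta)$, which does not affect Theorem \ref{thm:main}.}. By Theorems \ref{thm:bound}, \ref{thm:local} and \ref{thm:sample}, with high probability its output is at least $\match(G)$ and at most
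\[
\lambda\cdot\frac{(1+\eta)(1+4\eta\Delta)+16\eta\Delta}{1-\eta}\,\match(G)\leq\lambda(1+30\eta\Delta)\match(G)\ .
\]
For $\delta\in(0,1/2]$, choose $\eta=\delta^2$ and $\Delta=3\alpha+\lceil1/\delta\rceil$. Then $\eta\Delta\leq5\delta\alpha$ and $\lambda\leq2-1/(48\alpha^2)+8\min(1,\delta\alpha)\leq10$. The approximation factor is therefore $2-1/(48\alpha^2)+O(\delta\alpha)$. Taking $\delta$ to be a small constant multiple of $\epsilon$ gives the main result.

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1/2]$ there is a one-pass algorithm that, with high probability, returns a $\bigl(2-\frac{1}{48\alpha^2}+\epsilon\alpha\bigr)$ approximation of $\match(G)$ for any graph $G$ of arboricity at most $\alpha$. It uses $2^{O(\epsilon^{-2}\log(1/\epsilon))}\log n$ space, independently of $\alpha$. In particular, for fixed $\alpha$, the choice $\epsilon=1/(1200\alpha^3)$ gives a $\bigl(2-\frac1{50\alpha^2}\bigr)$ approximation in $O(\log n)$ space.
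\end{theorem}

\subsection{A (Nearly) Matching Lower Bound}
As in \cite{EHLMO15}, the source of hardness is the Boolean Hidden Matching problem. Let $h$ be a multiple of $4$. Alice holds $\xi\in\{0,1\}^h$. Bob holds a perfect matching on $[h]$ and a bit $\omega_{ij}$ for each of its edges $\{i,j\}$. They are promised that $\xi_i\oplus\xi_j\oplus\omega_{ij}$ is the same for all these edges. Any public-coin one-way protocol in which Bob finds this common value with probability $2/3$ uses $\Omega(\sqrt h)$ bits \cite{GKKRW08,VY11}.

We need a variant for sets of arbitrary density. Let $A$ and $B$ be disjoint sets of size $m$, and let $I\subseteq A$ and $J\subseteq B$. The \emph{overlap} of a perfect matching between $A$ and $B$ is the number of its edges that join $I$ to $J$. A random matching \emph{aligned with $(I,J)$} is generated as follows. Draw the overlap $w$ of a uniformly random perfect matching. Let $w^+$ be the largest integer with $w^+\leq\min(|I|,|J|)$ and $w^+\equiv w\pmod 4$. Then choose uniformly among the perfect matchings of overlap $w^+$. The overlap of an aligned matching is always at least $\min(|I|,|J|)-3$.

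\begin{lemma}\label{lem:align}
Fix $\gamma,\delta>0$ and let $a,b\in[\gamma m,(1-\gamma)m]$ be integers. Alice receives independent uniformly random sets $I\subseteq A$ and $J\subseteq B$ of sizes $a$ and $b$. Bob receives a perfect matching that is either uniformly random or aligned with $(I,J)$. A one-way protocol whose acceptance probabilities in the two cases differ by at least $\delta$ uses $\Omega(\sqrt m)$ bits.
\end{lemma}

\begin{proof}
Let $P(w)$ be the acceptance probability when the whole input is uniform among inputs of overlap $w$. The two acceptance probabilities are $\mathbb E[P(w)]$ and $\mathbb E[P(w^+)]$, where $w$ is hypergeometric with variance at most $m$ and mean $ab/m\leq\min(a,b)-\gamma^2m$. By Chebyshev's inequality, $w^+-w\geq\gamma^2m/2$ with probability $1-o(1)$. So for large $m$ there is an attainable overlap $w$ such that $h:=w^+-w\geq\gamma^2m/2$ and $|P(w^+)-P(w)|\geq\delta/2$.

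Given a Boolean Hidden Matching instance of size $h$, place a copy of $[h]\times\{0,1\}$ on each side. Alice puts the left vertices $(i,\xi_i)$ in $I$ and the right vertices $(i,\xi_i)$ in $J$. For both orientations $(i,j)$ of each of his edges, and for $c\in\{0,1\}$, Bob joins $(i,c)$ on the left to $(j,c\oplus\omega_{ij})$ on the right. The overlap is $h$ if the common value is $0$, and is $0$ otherwise. Now add fixed disjoint edges on new vertices: $w$ with ends in both $I$ and $J$, $a-w^+$ with an end in $I$ only, $b-w^+$ with an end in $J$ only, and $m-a-b+w$ with neither. The last count is nonnegative because $w$ is attainable. The resulting input has sizes $m,a,b$, and its overlap is $w^+$ or $w$ according to the common value.

Applying a public random permutation to each side makes this input uniform among those with its overlap. Running the protocol $O(\delta^{-2})$ times with fresh permutations therefore finds the common value with probability $2/3$.
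\end{proof}

The hard instance is a sequence of matchings between overlapping vertex sets. One way of aligning them hides a large matching, and another hides a small vertex cover. We compare both with uniform matchings, using the hybrid argument of Kapralov, Khanna and Sudan \cite{KKS15}. A similar pairing of complementary states, with staggered starting times, appears in the lower bound of Assadi, Jiang and Xiang \cite{AJX26} for the different problem of outputting a matching.

\begin{theorem}\label{thm:lower}
Fix $\alpha\geq1$ and $\rho<2-\sin^2\frac{\pi}{2\alpha+2}$. A one-pass algorithm that returns a $\rho$ approximation of $\match(G)$ with probability at least $2/3$ needs $\Omega(\sqrt n)$ bits, even if $G$ is bipartite with arboricity at most $\alpha$ and maximum degree at most $2\alpha$.
\end{theorem}

\begin{proof}
\emph{Parameters.} Let $K=2\alpha$ and $\theta=\pi/(K+2)$. For $0\leq k\leq K$ define
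\[
q_k=\frac{\sin((k+2)\theta)}{2\cos\theta\,\sin((k+1)\theta)}\ ,\qquad
b_k=\frac{\sin^2\theta}{\sin^2((k+1)\theta)}\ ,\qquad
s_k=\frac1{\max(q_k,1-q_k)}\ .
\]
Then $q_0=b_0=b_K=1$ and $q_K=0$. The identities $\sin(\phi+\theta)+\sin(\phi-\theta)=2\cos\theta\sin\phi$ and $\sin(\phi+\theta)\sin(\phi-\theta)=\sin^2\phi-\sin^2\theta$, applied with $\phi=(k+1)\theta$, give
\[
q_k+q_{K-k}=1\qquad\mbox{and}\qquad q_k=(1-b_k)q_{k-1}\quad(k\geq1)\ .
\]
Both $b_k$ and $s_k$ are unchanged when $k$ is replaced by $K-k$. The $q_k$ decrease, and $b_k,q_k\in(0,1)$ for $0<k<K$. It follows that $s_kq_k$ is nonincreasing in $k$, which means that
\begin{equation}\label{eq:room}
(1-b_k)s_k\leq s_{k-1}\qquad(1\leq k\leq K)\ .
\end{equation}
We have $q_\alpha=1/2$ and $s_0b_0=1$, and $s_kb_k=1/q_k-1/q_{k-1}$ for $1\leq k\leq\alpha$. So $\sum_{k\leq\alpha}s_kb_k=2$, and by symmetry
\begin{equation}\label{eq:gain}
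\sum_{k=0}^Ks_kb_k=4-s_\alpha b_\alpha=2(2-\sin^2\theta)\ .
\end{equation}
Fix an integer $T$ with $(2-\sin^2\theta)T/(T+K)>\rho$. Asymptotic notation below refers to an integer $N\to\infty$, with $\alpha$ and $T$ fixed.

\smallskip
\emph{Chains.} A \emph{chain} is a random sequence of vertex sets $A_0,\dots,A_K$ with $|A_k|=\lfloor s_kN\rfloor$. The set $A_K$ is fixed. For $k=K,\dots,1$, we obtain $A_{k-1}$ by keeping a uniformly random subset of $A_k$ of size $\lfloor(1-b_k)s_kN\rfloor$ and padding it with a fixed set of unused vertices. This is possible by \eqref{eq:room}. Let $A_{-1}=\emptyset$. A chain has the following properties.
\begin{enumerate}
\item[(i)] The sets $A_k\setminus A_{k-1}$, for $0\leq k\leq K$, are pairwise disjoint and have sizes $s_kb_kN+O(1)$. The set $A_K$ is disjoint from all the other $A_k$.
\item[(ii)] With probability $1-o(1)$, we have $|A_k\cap A_0|=q_k|A_k|+o(N)$ for all $k$. This follows by applying Chebyshev's inequality to each of the $k$ subsampling steps, since $\prod_{i=1}^k(1-b_i)=q_k$.
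\item[(iii)] Given $A_k,\dots,A_K$, the distribution of $(A_0,\dots,A_{k-1})$ is invariant under permutations of $A_k$.
\end{enumerate}

\smallskip
\emph{The stream.} Take independent chains $A^i$ and $B^i$, for $1-K\leq i\leq T$, on disjoint vertex sets. There are $n=\Theta(N)$ vertices in all. The stream consists of \emph{blocks} $(t,k)$, for $1\leq t\leq T$ and $0\leq k\leq K$, in lexicographic order. Block $(t,k)$ is a perfect matching between
\[
A^{t-k}_k\qquad\mbox{and}\qquad B^{t-K+k}_{K-k}\ .
\]
We omit the superscripts when discussing a single block. Each set of each chain is used by at most one block. Distinct blocks use distinct pairs of chains, so the graph is simple. It is bipartite, and by (i) its maximum degree is at most $K$. The edges of blocks with $k\in\{0,K\}$ are pendant. The other edges form a graph of maximum degree at most $2\alpha-1$, in which $r$ vertices span at most $\frac r2\min(r-1,2\alpha-1)\leq\alpha(r-1)$ edges. Pendant edges can be added to any forest, so the arboricity is at most $\alpha$.

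We define three distributions. In each of them the blocks are independent given the chains, and the blocks with $k\in\{0,K\}$ are uniformly random. A block with $0<k<K$ is
\begin{itemize}
\item uniformly random in $\mathcal D_{\rm null}$;
\item aligned with $(I,J)=(A_k\setminus A_{k-1},\ B_{K-k}\setminus B_{K-k-1})$ in $\mathcal D_{\rm large}$;
\item aligned with $(I,J)=(A_k\setminus A_0,\ B_{K-k}\cap B_0)$ in $\mathcal D_{\rm small}$.
\end{itemize}
Under $\mathcal D_{\rm large}$, take from every block the edges between $A_k\setminus A_{k-1}$ and $B_{K-k}\setminus B_{K-k-1}$. By (i) they form a matching, and by \eqref{eq:gain} its size is $2(2-\sin^2\theta)TN-O(1)$.

Under $\mathcal D_{\rm small}$, consider the $2(T+K)N$ vertices in the sets $A^i_0$ and $B^i_0$. They cover the blocks with $k\in\{0,K\}$. In any other block they miss only the edges from $I$ to vertices outside $J$, and there are at most $\bigl||I|-|J|\bigr|+3$ of these. By (ii) and the identity $1-q_k=q_{K-k}$, this is $o(N)$ with probability $1-o(1)$. In that case $\match(G)\leq2(T+K)N+o(N)$.

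\smallskip
\emph{The reduction.} By the choice of $T$, comparing the algorithm's output with a suitable threshold distinguishes $\mathcal D_{\rm large}$ from $\mathcal D_{\rm small}$ with advantage $1/3-o(1)$. It therefore distinguishes one of them, say $\mathcal D$, from $\mathcal D_{\rm null}$ with advantage at least $1/7$. Consider the hybrid distributions in which an initial segment of the blocks follows $\mathcal D$ and the rest are uniformly random. Two consecutive hybrids are distinguished with advantage at least $\delta=1/(7T(K+1))$. They differ in a single block $(t,k)$, and necessarily $0<k<K$.

Let $A$ and $B$ be the two chains of this block, and let $(I,J)$ be its pair of sets under $\mathcal D$. Condition on all other chains, on $A_k,\dots,A_K$, on $B_{K-k},\dots,B_K$, and on $|I|$ and $|J|$. This information has the same distribution in both hybrids. By (i) and (ii), there is a constant $\gamma>0$ such that $|I|/|A_k|$ and $|J|/|A_k|$ lie in $[\gamma,1-\gamma]$ with probability $1-o(1)$. We can therefore fix an outcome of the conditioning for which this holds and the advantage is at least $\delta/2$. By (iii), $I$ and $J$ are now independent uniformly random subsets of $A_k$ and $B_{K-k}$ with the given sizes.

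This yields a protocol for the problem in Lemma \ref{lem:align}. Alice samples the rest of the two chains conditioned on her input $(I,J)$. She generates the blocks before $(t,k)$ according to $\mathcal D$, runs the algorithm on them, and sends its memory to Bob. Bob uses his matching as block $(t,k)$. A later block that involves $A$ or $B$ uses a set $A_{k'}$ with $k'>k$ or a set $B_{k'}$ with $k'>K-k$. So all later blocks are uniform matchings between sets that have been fixed, and Bob can generate them himself. The two cases of the lemma produce exactly the two conditioned hybrids. Hence the memory has $\Omega(\sqrt N)=\Omega(\sqrt n)$ bits.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:lower} together determine the optimal factor up to the constant in its second-order term.

\begin{corollary}
For fixed $\alpha$, let $\rho^*(\alpha)$ be the infimum of the factors to which $\match(G)$ can be approximated in one pass and $O(\log n)$ space on graphs of arboricity at most $\alpha$. Then
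\[
2-\frac{\pi^2}{4(\alpha+1)^2}\leq\rho^*(\alpha)\leq2-\frac1{50\alpha^2}\ .
\]
The same bounds hold if $o(\sqrt n)$ bits of space are allowed.
\end{corollary}

\end{document}
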